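\documentclass[12pt,a4paper]{article}
\usepackage{amssymb,amsfonts,amsmath,amsthm,fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}

\def\Z{\mathbb{Z}}\def\Q{\mathbb{Q}}\def\R{\mathbb{R}}\def\C{\mathbb{C}}
\def\HH{\mathbb{H}}\def\PP{\mathbb{P}}\def\FF{\mathbb{F}}\def\Af{\mathbb{A}_f}
\def\Qb{\overline{\mathbb{Q}}}
\def\cA{\mathcal{A}}\def\cL{\mathcal{L}}\def\cM{\mathcal{M}}\def\cU{\mathcal{U}}
\def\cK{\mathcal{K}}\def\cS{\mathcal{S}}
\def\fm{\mathfrak{m}}\def\fh{\mathfrak{h}}\def\fG{\mathfrak{G}}
\def\fN{\mathfrak{N}}\def\fK{\mathfrak{K}}
\def\fsl{\mathfrak{sl}}\def\fsp{\mathfrak{sp}}\def\fso{\mathfrak{so}}
\def\tM{\widetilde{M}}\def\der{\mathrm{der}}\def\ad{\mathrm{ad}}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\GSp}{GSp}\DeclareMathOperator{\Sp}{Sp}
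\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\Th}{Th}
\DeclareMathOperator{\Sh}{Sh}\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\trdeg}{trdeg}

\title{Categoricity of the two sorted Siegel $j$-function\\ in genus at most eight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the two sorted $\cL_{\omega_1,\omega}$ theory of the uniformisation of the moduli space $\cA_g$ is categorical in every uncountable cardinality when $g\le 8$. Earlier results reached $g\le 3$. The arithmetic obstacle is the Mumford--Tate conjecture, which we prove for all products of abelian varieties of dimension at most $8$ over number fields, and in particular for all abelian fourfolds.
\end{abstract}

\section{Introduction}

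To ask whether an analytic covering map is determined by its algebraic properties is usually to ask whether certain Galois representations have large image. Categoricity theorems have therefore stopped where the known open image theorems stop. Here we go further by proving a new open image theorem.

Fix $g\ge1$. Let $\HH$ be the Siegel upper half space of genus $g$, with its action of $G=\GSp_{2g}(\Q)^+$. Let $\Gamma=\Sp_{2g}(\Z)$, and let $j:\HH\to\cA_g(\C)$ be the quotient map onto the coarse moduli space of principally polarised abelian varieties, embedded in a projective space over $\Q$. We consider structures
$$\cM=\big\langle\, \langle H;\{\delta\}_{\delta\in G},\{D\}\rangle,\ \langle F;+,\cdot,0,1\rangle,\ j:H\to\cA_g(F)\,\big\rangle,$$
with a function symbol for each $\delta\in G$ and a predicate for each special subdomain $D$ of a power of $\HH$ (see \S\ref{notation}). Let $\Th(j)$ be the first order theory of the standard structure on $\HH$ and $\C$. Let $T_g$ be $\Th(j)$ together with the standard fibres axiom
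$$\mathrm{SF}:\qquad \forall x\,\forall y\ \Big(j(x)=j(y)\to\bigvee_{\gamma\in\Gamma}x=\gamma y\Big).$$
The \emph{algebraic part} of a model is the substructure on $\Qb\subset F$ and $j^{-1}(\cA_g(\Qb))$.

\begin{thm}\label{thmcat}
Let $g\le 8$. Two models of $T_g$ are isomorphic if and only if their fields have the same transcendence degree, and $T_g+\trdeg(F)\ge\aleph_0$ has exactly one model in each infinite cardinality.

For arbitrary $g$, two models are isomorphic if and only if they have the same transcendence degree and isomorphic algebraic parts.
\end{thm}

For $g=1$ the predicates $D$ are definable from the group action, and the statement about infinite transcendence degree is the theorem of Harris \cite{Har}. Daw and Harris \cite{DH} extended it to modular and Shimura curves. Eterovi\'c \cite{Ete} introduced predicates for special domains, related categoricity of Shimura varieties to open image conditions, and obtained it for $\cA_2$ and $\cA_3$. At $g=4$ one meets the first open case of the Mumford--Tate conjecture, and most of our work goes into the following.

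\begin{thm}\label{thmmt}
The Mumford--Tate conjecture holds for every product of abelian varieties of dimension at most $8$ over a number field.
\end{thm}

In dimension at most $5$ this was known unless there is a four dimensional factor with endomorphism ring $\Z$ \cite{MZ,Lom}. Many higher dimensional cases are due to Pink \cite{Pin} and Vasiu \cite{Vas}, and the conjecture is stable under products \cite{Com}. For the remaining fourfolds, Mumford's examples \cite{Mum} show that the Galois image can have type $\SL_2^3$, and the problem is to exclude this when the Mumford--Tate group is $\GSp_8$. A proof was announced by Zhao (see \cite[Remark 2.20]{Lom}), but the case is still listed as open in \cite{BBU}, and we do not use that announcement. We do not prove categoricity for $g\ge9$.

\subsection{Strategy}

Suppose that the $\ell$-adic monodromy groups of $A$ have a factor $\SL_2$. Then the Hecke orbit of $A$ contains a Galois stable product of trees. We attach to its points the $2$-power level structures in one orbit of (essentially) the $2$-adic monodromy group. If that group is too small, then there are far more independent polynomials than points of small height, and Siegel's lemma gives a small polynomial vanishing at all such points.

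We extrapolate at one fixed prime $p$. The Frobenius torus moves points of the trees inside $p$-adic discs. A Schwarz lemma and the product formula then make the polynomial vanish on the whole product of trees, which contradicts Andr\'e's theorem on geometric monodromy.

The extrapolation follows the pattern of Schneider's method. Transcendence methods were applied to the isogeny theorem in \cite{CC,MW}, and our use of a tower of covers is close in spirit to the arithmetic Lefschetz--Nori theorems of Bost and Charles \cite{BC}. The reduction to $\SL_2$ factors uses Pink's results and a form of Vasiu's shifting process.

On the model theoretic side we use the principle of \cite{Har} that an open image theorem reduces a type to a finite piece of it. We work through the finite subsets of a transcendence basis, as with the independent systems of \cite{BHP,Ete}. The independence needed comes from the commutator argument that \cite{Har} takes from Ribet.

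\subsection{Notation}\label{notation}
\begin{itemize}
\item For an abelian variety $A$ over a finitely generated field $K\subset\C$, put $\Lambda=H_1(A(\C),\Z)$, $V=\Lambda\otimes\Q$ and $\Lambda_\ell=\Lambda\otimes\Z_\ell$. The group $\Gal_K=\Gal(\overline K/K)$ acts on $\Lambda\otimes\widehat\Z$ through $\rho=(\rho_\ell)$.
\item $M\subset\GL(V)$ is the Mumford--Tate group and $\tM$ is the simply connected cover of $M^\der$. The identity component of the Zariski closure of $\rho_\ell(\Gal_K)$ is $M_\ell$. The conjecture says that $M_\ell=M\otimes\Q_\ell$. A \emph{constituent} is an irreducible $M$-submodule of $V\otimes\Qb$.
\item For $\tau\in\HH^r$, let $A_\tau$ be the corresponding product of abelian varieties, $M_\tau$ its Mumford--Tate group, and $D_\tau=M_\tau(\R)^+\tau$. The sets $D_\tau$ are the \emph{special subdomains}. We call $\tau$ \emph{generic} in $D_\tau$, and \emph{special} if $D_\tau=\{\tau\}$.
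\item $k_0\subset\Qb$ is the field generated by the $j(\tau)$ with $\tau$ special.
\item $h$ is the absolute logarithmic Weil height.
\end{itemize}

\section{Geometry and arithmetic}

\subsection{Galois representations on Tate modules}

Until \S\ref{seclarge}, $A$ is an abelian variety of any dimension over a number field $K$. The groups $M$ and $M_\ell$ are unaffected by isogenies, powers and finite extensions of $K$. We may therefore assume that $A=A_0^2$ with $A_0$ principally polarised, that all endomorphisms and $3$-torsion points are defined over $K$, and that $\rho_\ell(\Gal_K)\subset M_\ell(\Q_\ell)$ for all $\ell$. We quote the following results.

\begin{itemize}
\item[(F1)] $M_\ell$ is a reductive subgroup of $M\otimes\Q_\ell$, and both have commutant $\End(A)\otimes\Q_\ell$. This also holds over finitely generated fields \cite{Del2,Fal}.
\item[(F2)] The two groups have the same connected centre \cite[Theorem 1.3.1]{Vas}.
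\item[(F3)] Their geometric simple factors are classical and act through minuscule weights \cite{Del1}, \cite[Corollary 5.11]{Pin}. An abelian variety of dimension $5$, $6$, $7$ or $8$ with geometric endomorphism ring $\Z$ has $M_\ell=\GSp$ \cite[Theorem 5.14]{Pin}.
\item[(F4)] (Serre, see \cite[\S3]{Chi}.) For infinitely many places $v\mid p$ of good reduction, a power $\pi$ of the Frobenius of the reduction $A_v$ generates a Zariski dense subgroup of a $\Q$-torus $T\subset\Q[\pi]^\times$ which is a maximal torus of $M_\ell$ for every $\ell\ne p$.
\item[(F5)] $\rho_\ell(\Gal_K)$ is open in $M_\ell(\Q_\ell)$ \cite{Bog}. For large $\ell$ it contains the image of a hyperspecial subgroup of the simply connected cover of $M_\ell^\der$ \cite[Th\'eor\`eme 2]{Win}, \cite{HL}. After a finite extension of $K$ we have $\rho(\Gal_K)=\prod_\ell\rho_\ell(\Gal_K)$ \cite{Ser}.
\item[(F6)] Every $\Gal_\Q$-conjugate of the $M$-conjugacy class of the Hodge cocharacter $\mu$ contains a cocharacter of $M_\ell\otimes\C_\ell$, namely a Hodge--Tate cocharacter at a place above $\ell$ \cite{Sen,Bla}.
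\end{itemize}

Fix $v$ as in (F4), unramified over $p>3$. Fix also an embedding $\Qb\to\Qb_p$ above $v$. It gives a valuation $\ord$ with $\ord p=1$, and identifies the prime to $p$ Tate modules of $A$ and $A_v$. The next three subsections prove the following.

\begin{pro}\label{key}
Let $\alpha$ be a character of $T\otimes\Qb$, and let $N$ be a $\Q$-simple normal subgroup of $M^\der$. Suppose that, for all large $\ell$ and all embeddings $\Qb\to\Qb_\ell$, $\alpha$ is a root of a normal subgroup $S$ of type $A_1$ in $M_\ell\otimes\Qb_\ell$ which does not centralise $N$. Then $N\otimes\Q_2\subset M_2$.
\end{pro}

Implied constants may depend on $A$ and on the fixed choices below, but not on the variables $n$, $s$, $u$.

\subsection{Trees in the Hecke orbit}

Let $Z\subset\End^0(A)$ be the tensor product of the centre of $\End^0(A_0)$ with $\Q(i)$, where $i(x,y)=(-y,x)$. It is a product of CM fields, on which the Rosati involution is complex conjugation. Let $C$ be the $\Q$-torus of those $z\in Z^\times$ for which $z\bar z$ is scalar. Its role is to keep polarisations principal. Put $M'=MC$ and $T'=TC$. Then $M'$ consists of symplectic similitudes and has derived group $M^\der$. The torus $T'$ lies in the commutative semisimple algebra $Z_\pi\subset\End^0(A_v)$ generated by $Z$ and $\pi$. Let $E$ be a Galois number field splitting $Z_\pi$, and let $e=[E:\Q]$.

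The coroot $\alpha^\vee$ does not depend on $\ell$ or on the embedding. Indeed, it is orthogonal to $\ker\alpha$ for the Weyl invariant form $\sum\chi^2$, where $\chi$ runs through the weights of $T$.

By (F1), each eigenspace $V_\phi$ of $Z$ is isotypic for $M_\ell$. By (F3), $S\cong\SL_2$ acts on $V_\phi$ either trivially or by copies of the standard representation, and it acts in the same way on the dual space $V_{\bar\phi}\ne V_\phi$. Extend this action to $\GL_2$ as follows. On the spaces of the second kind use the standard representation. On each pair $V_\phi,V_{\bar\phi}$ of the first kind use the characters $\det$ and $1$, in an order fixed once and for all. We get an embedding $\iota:\GL_2\to M'$ with multiplier $\det$, whose image is normalised by $M_\ell C$. If $\iota(\diag(z,z^{-1}))=\alpha^\vee(z)$, then
$$\zeta(z)=\iota(\diag(z,z)),\qquad \lambda(z)=\iota(\diag(z,1))$$
are cocharacters of $C$ and $T'$ which are defined over $E$ and independent of $\ell$. Since $\lambda$ has weights $0$ and $1$, we have $\lambda(z)=1-\epsilon+z\epsilon$ for an idempotent $\epsilon\in Z_\pi\otimes E$.

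\begin{lem}\label{iota}
For all large $\ell$ and every embedding $E\to\Q_\ell$, we can choose $\iota$ over $\Q_\ell$ so that $\GL_2(\Z_\ell)$ is the stabiliser of $\Lambda_\ell$, and the image of $\Gal_K$ in $S^\ad(\Q_\ell)$ lies between $\PSL_2(\Z_\ell)$ and $\PGL_2(\Z_\ell)$.
\end{lem}

\begin{proof}
The group $M_\ell$ is split, so by (F5) we may identify $S$ with $\SL_2$ in such a way that $\rho_\ell(\Gal_K)\supset\SL_2(\Z_\ell)$. The Galois image in $\PGL_2(\Q_\ell)$ is compact, and hence lies in $\PGL_2(\Z_\ell)$. The image of $\pi$ has eigenvalue ratio $\alpha(\pi)\in E\setminus\{1\}$, which is not $1$ modulo $\ell$ for large $\ell$. So it can be diagonalised over $\Z_\ell$, and we may assume that $\iota(\diag(z,1))=\lambda(z)$. For large $\ell$ the idempotent $\epsilon$ preserves $\Lambda_\ell$. Hence so does the maximal compact subgroup $\GL_2(\Z_\ell)$.
\end{proof}

For $a\in E^\times$ put $r(a)=\mathrm{N}_{E/\Q}\lambda(a)\in T'(\Q)$ and $r'(a)=\mathrm{N}_{E/\Q}\zeta(a)\in C(\Q)$. These are polynomial functions of $a$. Fix a basis $\omega_1,\dots,\omega_e$ of $\mathcal O_E$. A sufficiently divisible multiple $m$ of $6p$ has the following two properties.
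\begin{itemize}
\item If $a\in1+m\mathcal O_E$, then $r(a)$ and $r'(a)$ are invertible in $\End(A_v)\otimes\Z_q$ and $\End(A)\otimes\Z_q$ respectively, for every prime $q\nmid\mathrm{N}_{E/\Q}(a)$. Both act trivially on $\Lambda/3\Lambda$.
\item As a polynomial in $y_1,\dots,y_e$,
\begin{equation}\label{rpoly}
r\Big(1+\frac mp\sum y_i\omega_i\Big)\in 1+p\,\End(A_v)\otimes\Z_p[y_1,\dots,y_e].
\end{equation}
\end{itemize}
Let $P$ be the set of large primes $\ell$ which are norms of elements $\varpi_\ell\in1+m\mathcal O_E$. By Chebotarev's theorem, $|P\cap(X,2X]|\gg X/\log X$ for large $X$. Multiplying by a unit congruent to $1$ modulo $m$, we arrange that all conjugates of $\varpi_\ell$ have absolute value $\ll\ell^{1/e}$. For $\ell\in P$, take $\iota_\ell$ from Lemma \ref{iota} for the embedding defined by $\varpi_\ell$, and put $t_\ell=r(\varpi_\ell)$. For finite $R\subset P$ put $t_R=\prod_{\ell\in R}t_\ell$.

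Let $\cS$ be the set of lattices $s\subset V$ such that $s_\ell\in\iota_\ell(\GL_2(\Q_\ell))\Lambda_\ell$ for $\ell\in P$, and $s_\ell=\Lambda_\ell$ otherwise. For $\ell\in P$, the lattice $s_\ell$ determines a vertex of the tree of $\PGL_2(\Q_\ell)$. Let $d_\ell(s)$ be its distance from the vertex $o$ given by $\Lambda_\ell$. Through the prime to $p$ Tate modules, $\Gal_K$ and the $t_\ell$ act on $\cS$, as follows.

The element $t_\ell$ translates the tree at $\ell$ by one step along the diagonal apartment, which passes through $o$. In every other tree it fixes the diagonal apartment pointwise. Call $s$ \emph{aligned at $\ell$} if the path from $o$ to $s_\ell$ passes through $t_\ell o$. Then:
\begin{itemize}
\item[(T1)] If $s$ is aligned at all $\ell\in R$, and $d_\ell(s)=0$ for all $\ell$ in a finite set $Q'\subset P$, then passing from $s$ to $t_{Q'}t_R^{-1}s$ lowers $d_\ell$ by one on $R$, raises it by one on $Q'$, and leaves it unchanged elsewhere.
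\end{itemize}
The group $\Gal_K$ fixes $o$. The groups $\PSL_2(\FF_\ell)$ are simple and pairwise non-isomorphic, so by Lemma \ref{iota} and Goursat's lemma the Galois image in any finite product $\prod\PGL_2(\FF_\ell)$ contains $\prod\PSL_2(\FF_\ell)$. Hence:
\begin{itemize}
\item[(T2)] We have $d_\ell(\sigma s)=d_\ell(s)$. For Haar random $\sigma\in\Gal_K$, the events `$\sigma s$ is aligned at $\ell$', for the primes with $d_\ell(s)>0$, are independent and have probability $1/(\ell+1)$.
\end{itemize}

Each $s\in\cS$ defines an abelian variety $A_s$ isogenous to $A$. It has a principal polarisation which is a rational multiple of that of $A$, and it inherits a fixed level $3$ structure from $A$. Let $g_0=\dim A$. Embed the $2g_0$-th fibre power of the universal abelian scheme with level $3$ structure in a projective space $\PP$ over $\Z[1/3]$. Put
$$\cU=(M_2C)(\Q_2)\cap\GL(\Lambda_2),$$
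and let $\cU_n$ be its image modulo $2^n$. The group $\cU$ contains $\rho_2(\Gal_K)$, the $t_\ell$ and the $r'(\varpi_\ell)$. Fix a basis $(x_i)$ of $\Lambda$. For $s\in\cS$ and $u\in\cU$, define
$$\xi(s,u)=(\xi_1,\dots,\xi_n)\in\PP(\Qb)^n,\qquad \xi_k=(2^{-k}ux_i)_i\in A_s[2^k]^{2g_0}.$$
Then $\sigma\xi(s,u)=\xi(\sigma s,\rho_2(\sigma)u)$ for $\sigma\in\Gal_K$. Let $O_n$ be the set of all the $\xi(s,u)$. We order these points by the quantity
$$\Phi(s)=\sum_{\ell\in P}\ell\,\frac{d_\ell(s)(d_\ell(s)+1)}2 .$$

\begin{lem}\label{count}
For $B\ge0$, the set of $\xi(s,u)$ with $\Phi(s)\le B$ has at most $\exp(2B)\,|\cU_n|$ elements. Every component of $\xi(s,u)$ satisfies $h(\xi_k)\ll1+\Phi(s)$.
\end{lem}

\begin{proof}
The element $z=r'(\varpi_\ell)\in\End^0(A)$ gives $\xi(zs,zu)=\xi(s,u)$, and it acts on $\cS$ as the scalar $\ell\in\GL_2(\Q_\ell)$ does. So the set $\xi(s,\cU)$ depends only on the vertices determined by $s$. There are at most $2^B$ sequences $(d_\ell)$ with $\sum\ell d_\ell\le B$, and each accounts for at most $\prod(\ell+1)^{d_\ell}\le\exp(B)$ families of vertices.

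For the same reason we may assume that $s$ is a sublattice of $\Lambda$ of index $\prod\ell^{g_0d_\ell(s)}$. Then the Faltings height of $A_s$, and hence the Weil height of its moduli point, is $\ll1+\Phi(s)$ \cite{Fal}. The difference between the Weil and N\'eron--Tate heights on an abelian scheme is bounded linearly by the height on the base \cite[Theorem A.1]{DGH}, and the $\xi_k$ are torsion points.
\end{proof}

\subsection{Two $p$-adic lemmas}

Let $W$ be the ring of Witt vectors of $\overline{\FF}_p$. Call a series $\sum c_\beta y^\beta\in W[[y_1,\dots,y_e]]$ \emph{admissible} if $\ord c_\beta\ge|\beta|$ for all $\beta$. For a multihomogeneous polynomial $f$ on $\PP\times\dots\times\PP$ with integer coefficients, we compute $\ord f(\xi)$ using $p$-adically primitive coordinates for each $\xi_k$.

\begin{lem}\label{analytic}
Given $f$, $s$ and $u$, there is an admissible series $\Psi$ such that
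$$\ord\Psi(y)=\ord f\big(\xi(t_Rs,t_Ru)\big)\qquad\text{whenever}\quad\prod_{\ell\in R}\varpi_\ell=1+m\sum y_i\omega_i .$$
\end{lem}

\begin{proof}
The variety $A_s$, with its prime to $p$ torsion points, extends over $W$. Let $\bar A_s$ be the special fibre. Its covariant Dieudonn\'e module $\mathbb D$, and the Hodge filtration $\mathrm{Fil}\subset\mathbb D$ of the lift $A_s$, are identified with those of $A$. The element $t=t_R$ induces an isomorphism $\bar A_s\to\bar A_{ts}$. This respects the polarisations and level $3$ structures, and carries the torsion points defined by $u$ to those defined by $tu$. So $\xi(ts,tu)$ comes from the lift of $\bar A_s$ with Hodge filtration $t^{-1}\mathrm{Fil}$.

Let $W\langle y\rangle$ be the $p$-adic completion of $W[y_1,\dots,y_e]$, and let $t(y)$ be the polynomial \eqref{rpoly}. Then $t(y)^{-1}\mathrm{Fil}$ is an isotropic direct summand of $\mathbb D\otimes W\langle y\rangle$ which is congruent to $\mathrm{Fil}$ modulo $p$. By Grothendieck--Messing theory \cite[V.1.10]{Mes}, it defines a principally polarised formal abelian scheme over $W\langle y\rangle$ which is constant modulo $p$. The prime to $p$ torsion points lift uniquely. They give $n$ points of $\PP$, each having coordinates in $W\langle y\rangle$ with one coordinate a unit. Evaluate $f$ at these points and replace $y$ by $py$.
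\end{proof}

\begin{lem}\label{schwarz}
Suppose that an admissible series $\Psi$ vanishes at a proportion $\eta$ of the points of $I^e$, where $I$ is a set of $B$ consecutive integers. Then for all $y\in\Z^e$,
$$\ord\Psi(y)\ge\frac{\eta B}{e\,(1+\log_pB)^{e}} .$$
\end{lem}

\begin{proof}
Assume that $\Psi\ne0$, and let $\nu$ be the least valuation of a coefficient. First let $e=1$. By Weierstrass preparation, $\Psi$ is the product of $p^\nu$, a unit of $W\langle y\rangle$, and a monic polynomial. By admissibility this polynomial has degree at most $\nu$. For each of its roots $y_0$, at most one $y\in I$ has $\ord(y-y_0)>\log_pB$. So $\ord\Psi(y)\le\nu(1+\log_pB)$ for all but at most $\nu$ elements of $I$.

In general, regard $\Psi$ as a series in $y_2,\dots,y_e$, and apply this to a coefficient in which the valuation $\nu$ occurs. For all but at most $\nu$ values of $y_1$, the specialised series is admissible and has a coefficient of valuation at most $\nu(1+\log_pB)$. Specialising the variables one after another, we get $\eta\le e\nu(1+\log_pB)^e/B$. Finally, $\ord\Psi(y)\ge\nu$ on $\Z^e$.
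\end{proof}

\subsection{The auxiliary polynomial}

\begin{lem}\label{aux}
Let $n$ be large. Let $\Omega$ be a set of complex points $(\xi_1,\dots,\xi_n)$ in the Zariski closure of $O_n$. Suppose that all their components lie over one point of the moduli space, and that $2\xi_1=0$ and $2\xi_{k+1}=\xi_k$. Then
$$|\Omega|\le2[K:\Q]\exp(2\sqrt n)\,|\cU_n| .$$
\end{lem}

\begin{proof}
Suppose not. Put $b=4^{g_0}$, so that $|\Omega|\le b^n$.

\emph{Construction.} Given $\xi\in\Omega$ and $k\le n$, there is a form of degree $b$ on $\PP$ which is nonzero at $\xi_k$ and vanishes at the other $b-1$ halves of $2\xi_k$. The product of these forms over $k$ is nonzero at $\xi$ and vanishes on the rest of $\Omega$. Hence some $|\Omega|$ monomials of multidegree $(b,\dots,b)$ are linearly independent on $\Omega$.

We ask that an integer combination $f$ of these monomials vanish at every $\xi(s,u)$ with $\Phi(s)\le\sqrt n$. By Lemma \ref{count}, these conditions and their $\Gal_\Q$-conjugates are at most $|\Omega|/2$ linear equations, each of height $\ll n^{3/2}$. Siegel's lemma \cite[\S2.9]{BG} gives a nonzero solution with $\log\|f\|\ll n^{3/2}$, where $\|f\|$ is the sum of the absolute values of the coefficients. This $f$ does not vanish identically on $\Omega$. We obtain a contradiction by showing, by induction on $\Phi(s)$, that $f$ vanishes on $O_n$.

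\emph{An upper bound.} Suppose that $f(\xi)\ne0$ for $\xi=\xi(s,u)$, with $\Phi(s)$ minimal. Put $L=\max_\ell\ell\,d_\ell(s)$. Then $\sqrt n<\Phi(s)\le L^3$, so $L$ is large. The product formula and Lemma \ref{count} give
\begin{equation}\label{liouville}
\int_{\Gal_K}\ord f(\sigma\xi)\,d\sigma\ \ll\ \log\|f\|+\sum_{k\le n}h(\xi_k)\ \ll\ n\,\Phi(s)\ \le\ L^9 .
\end{equation}
The integrand is nonnegative.

\emph{Choice of primes.} Put $w=12e$ and $X=L/(4w)$. We claim that there is a set $Q\subset P\cap(X,2L]$ with $|Q|\gg L/\log L$ and the following property. For a set of $\sigma$ of measure $\gg1/L$, there is a finite $R\subset P$ such that
\begin{equation}\label{descent}
\Phi(t_{Q'}t_R^{-1}\sigma s)<\Phi(s)\qquad\text{for all }Q'\subset Q\text{ with }|Q'|=w .
\end{equation}

Suppose first that $d_\ell(s)=0$ for at least half of the $\ell\in P\cap(X,2X]$, and let $Q$ consist of these primes. Let $R=\{\ell_0\}$, where $\ell_0d_{\ell_0}(s)=L$. By (T2), $\sigma s$ is aligned at $\ell_0$ with probability at least $1/(L+1)$. When it is, (T1) shows that $R$ lowers $\Phi$ by $L$, while $Q'$ raises it by at most $2wX=L/2$.

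Otherwise $d_\ell(s)>0$ for $\gg L/\log L$ primes in $(X,2X]$. Divide these primes into $8w^2$ nearly equal groups. By (T2), with probability $\gg(\log L)^{-8w^2}\gg1/L$, every group contains a prime at which $\sigma s$ is aligned. Let $R$ consist of one such prime from each group. Let $Q=P\cap(L,2L]$, on which $d_\ell(s)=0$. Then $R$ lowers $\Phi$ by more than $8w^2X=2wL$, while $Q'$ raises it by at most $2wL$. This proves the claim.

\emph{A lower bound.} Fix $\sigma$ and $R$ as in the claim. Let $\Psi$ be the series that Lemma \ref{analytic} attaches to $f$, $t_R^{-1}\sigma s$ and $t_R^{-1}\rho_2(\sigma)u$. By \eqref{descent} and minimality, $\Psi$ vanishes at the points $y\in\Z^e$ which correspond to the products $\prod_{\ell\in Q'}\varpi_\ell$. These products are distinct, there are $\gg(L/\log L)^w$ of them, and their conjugates have absolute value $\ll L^{w/e}=L^{12}$. So the zeros make up a proportion $\gg(\log L)^{-w}$ of a box whose side has order $L^{12}$. Apply Lemma \ref{schwarz} at the point $y$ corresponding to $\prod_{\ell\in R}\varpi_\ell$. We get
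$$\ord f(\sigma\xi)\gg L^{12}(\log L)^{-w-e}.$$
The integral in \eqref{liouville} is therefore $\gg L^{11}(\log L)^{-w-e}$, which is impossible for large $L$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Let $x$ be the Hodge structure on $V$, and $X'$ its $M'(\R)$-conjugacy class. Let $\cK\subset M'(\Af)$ be the subgroup which preserves $\Lambda\otimes\widehat\Z$ and acts trivially modulo $3$. Let $\cK(2^n)$ be its subgroup acting trivially modulo $2^n$. The complex varieties
$$\Sh_n=M'(\Q)\backslash X'\times M'(\Af)/\cK(2^n)$$
are finite \'etale over $\Sh_0$. Their moduli interpretation gives morphisms $\Sh_n\to\PP\times\dots\times\PP$, which are injective on the fibres over $\Sh_0$. Write $s=a_s\Lambda$ with $a_s\in\prod'_{\ell\in P}\iota_\ell(\GL_2(\Q_\ell))$. Then $[x,a_su]$ maps to $\xi(s,u)$. Let $Y_n\subset\Sh_n$ be the Zariski closure of the set of all $[x,a_su]$. It is stable under the right action of $\cU$, and $Y_{n+1}$ maps onto $Y_n$.

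Regard $N^\ad$ as a quotient of $M'$. The image of $x$ has Mumford--Tate group $N^\ad$, and so has trivial stabiliser in $N^\ad(\Q)$. Since $S$ does not centralise $N$, the $a_s$ have unbounded image in $N^\ad(\Af)$. Therefore $Y_0$ has infinite image in a Shimura variety for $N^\ad$. Choose an irreducible component of $Y_0$ with infinite image, let $Y$ be its smooth locus, and pick a point $[x,a_s]\in Y$.

The generic Mumford--Tate group on $Y$ lies between $M$ and $M'$. By Andr\'e's theorem \cite{And}, the connected algebraic monodromy group $N_Y$ of $Y$ is normal in $M^\der$, and hence in $M'$. It contains $N$. Otherwise the period map would give a nonconstant holomorphic map from a finite cover of $Y$ to the bounded domain of $N^\ad$.

Each $Y_n$ contains a connected component of the preimage of $Y$, and we can choose these components compatibly. Let $\Delta$ be the closure of the monodromy group of $Y$ in the $2$-component $\cK_2$ of $\cK$. Then there is $\kappa\in\cK_2$ such that, for every $n$, the fibre of $Y_n$ over $[x,a_s]$ contains $\Delta\kappa\,\cU$ modulo $2^n$.

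If $\Lie(\kappa^{-1}\Delta\kappa)$ were not contained in $\Lie\cU$, then a one parameter subgroup transverse to $\cU$ would show that this set has $\gg2^n|\cU_n|$ elements. That contradicts Lemma \ref{aux}. So an open subgroup of $\kappa^{-1}\Delta\kappa$ lies in $M_2C$. Taking Zariski closures gives $N_Y\otimes\Q_2\subset M_2C$. Since $N$ is semisimple, $N\otimes\Q_2\subset M_2$.
\end{proof}

\subsection{The Mumford--Tate conjecture}

Fix $\ell$ and an embedding $\Qb\to\Qb_\ell$. Let $\fh\subset\fm$ be the Lie algebras of $M_\ell^\der$ and $M^\der$ over $\Qb_\ell$. By (F1), every constituent is irreducible under $\fh$, and the centre of $M_\ell$ is central in $M$. The following lemma is a form of the shifting argument of \cite[\S1.6]{Vas}.

\begin{lem}\label{shift}
Let $U_1$ be a constituent and $U_2$ a representation of $\fm$. If they are isomorphic over $\fh$, then they are isomorphic over $\fm$.
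\end{lem}

\begin{proof}
Both are irreducible. Complex conjugation acts on the Dynkin diagram of $M$ by the opposition involution, which is central, and Brauer classes split over cyclotomic extensions. So there is a CM field $E'$ over which $U_1$ is defined as an $M$-submodule of $V\otimes E'$, and $U_2$ as a representation of $\tM$. Regard them as $E'$-vector spaces. Then $U_1$ is a rational Hodge structure of type $\{(-1,0),(0,-1)\}$.

Let $\nu$ be the component of $d\mu$ in the derived Lie algebra. For each $\phi:E'\to\C$, the operator $d\mu$ acts on $U_1\otimes_\phi\C$ as $\nu+c_\phi$, where $c_\phi\in\Q$ and $c_\phi+c_{\bar\phi}=1$. By (F6), every Galois conjugate of the conjugacy class of $\nu$ meets $\fh\otimes\C_\ell$. Hence $\nu$ has the same eigenvalues, with multiplicity, on $U_1\otimes_\phi\C$ and $U_2\otimes_\phi\C$ for every $\phi$. As $\bar\nu=-\nu$, the operators $\nu+c_\phi$ define a Hodge structure of the same type on $U_2$. It factors through the group generated by $\tM$ and the torus $\{z\in E'^\times:z\bar z\in\Q\}$, and its Weil operator induces a Cartan involution on this group modulo scalars. It is therefore polarisable \cite[\S1.1]{Del1}. So $U_2=H_1(A',\Q)$ for an abelian variety $A'$ over a finitely generated field.

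The Mumford--Tate group of $A\times A'$ has derived Lie algebra $\fm$, so its $\ell$-adic group has derived Lie algebra $\fh$. The $E'$-determinants of $U_1$ and $U_2$ are isomorphic Hodge structures, so the connected centre of the Mumford--Tate group acts on $U_1$ and $U_2$ by the same character. An $\fh$-isomorphism $U_1\otimes_{E'}\Qb_\ell\to U_2\otimes_{E'}\Qb_\ell$ therefore commutes with the whole $\ell$-adic group of $A\times A'$. By (F1) it commutes with $\fm$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmmt}]
We may choose $p\ne\ell$. By (F2) it suffices to show that $\fh=\fm$. We first show that their images $\fh_U\subset\fm_U$ on each constituent $U$ are equal. If $\dim U>8$, then $U$ comes from a simple factor of dimension $5$, $6$, $7$ or $8$ with endomorphism ring $\Z$, and (F3) applies. So let $2\le\dim U\le8$. By (F3), both images occur in the following list.
$$\begin{array}{ll}
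\text{not self-dual:}&\fsl_3,\dots,\fsl_8,\quad\fsl_2\otimes\fsl_3,\quad\fsl_2\otimes\fsl_4;\\
\text{symplectic:}&\fsp_2,\ \fsp_4,\ \fsp_6,\ \fsp_8,\quad\fsl_2\otimes\fsl_2\otimes\fsl_2;\\
\text{orthogonal:}&\fso_4,\ \fso_6,\ \fso_8,\quad\mathfrak{spin}_7,\quad\fsl_2\otimes\fsp_4 .
\end{array}$$
Here $\otimes$ denotes the tensor product of the standard representations. By Lemma \ref{shift}, applied to $U$ and its dual, the two images lie in the same row.

Neither of $\mathfrak{spin}_7$ and $\fsl_2\otimes\fsp_4$ contains the other. They are the restrictions of a half-spin representation of $\fso_8$ to $\fso_7$ and $\fso_3\times\fso_5$, and in both cases the other half-spin representation has the same restriction. So Lemma \ref{shift} excludes a proper inclusion in the last row. If $\fh_U\ne\fm_U$, then the inclusion is therefore one of
\begin{equation}\label{three}
\fsl_2\otimes\fsl_3\subset\fsl_6,\qquad\fsl_2\otimes\fsl_4\subset\fsl_8,\qquad\fsl_2\otimes\fsl_2\otimes\fsl_2\subset\fsp_8 .
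\end{equation}

The constituent $U$ corresponds to a character of the centre of $\End^0(A)$. The weights of $T$ on $U$ come from the extensions of this character to $Z_\pi$, so they form a set $\Xi$ which is independent of $\ell\ne p$ and of the embedding of $\Qb$. The rank of $\fh_U$ is the dimension of the affine span of $\Xi$. In each case of \eqref{three} this is less than the rank of $\fm_U$. So if a case of \eqref{three} occurs once, then it occurs for all $\ell\ne p$ and all embeddings.

Now $\Xi$ is the vertex set of a cube or of a prism over a simplex. The roots of the $\fsl_2$ factors are exactly the $\alpha$ for which $\Xi$ is a disjoint union $\Xi'\sqcup(\Xi'+\alpha)$, and this description does not involve $\ell$. Take such an $\alpha$. As $\fm_U$ is simple, some $\Q$-simple normal subgroup $N$ of $M^\der$ acts on $U$ with Lie algebra $\fm_U$. It acts irreducibly, so the $\fsl_2$ factors do not centralise it. Proposition \ref{key} now gives $\fh_U=\fm_U$ for $\ell=2$, a contradiction.

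It follows that $\fh$ surjects onto every simple factor of $\fm$. If $\fh\ne\fm$, then by Goursat's lemma $\fh$ projects onto the graph of an isomorphism $\fm_2\to\fm_1$ between two distinct factors. Let $\theta$ be the endomorphism of $\fm$ which replaces the $\fm_1$-component by the image of the $\fm_2$-component. It is the identity on $\fh$ and kills $\fm_1$. Take a constituent $U$ on which $\fm_1$ acts nontrivially. Then $U$ and its pullback by $\theta$ contradict Lemma \ref{shift}.
\end{proof}

The same proof applies to an abelian variety of any dimension whose constituents all have dimension at most $8$.

\subsection{Large subgroups}\label{seclarge}

Let $A_\tau$, with its factors and their polarisations, be defined over a finitely generated field $K\subset\C$. Call a closed subgroup $\fN\subset\Gal_K$ \emph{large} if $\rho(\fN)$ contains the image of an open subgroup of $\tM(\Af)$.

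\begin{lem}\label{large}
\begin{itemize}
\item[(a)] Let $k\ge1$. In a compact open subgroup of $\tM(\Af)$, the commutators of $k$-th powers topologically generate an open subgroup. In particular, the closed commutator of two large subgroups is large.
\item[(b)] If $K$ is a number field and $A_\tau$ satisfies the Mumford--Tate conjecture, then $\Gal(\Qb/Kk_0)$ is large.
\item[(c)] Suppose that $\tau=(\tau^1,\dots,\tau^r)$, where the groups $M_{\tau^i}^\ad$ are $\Q$-simple and have product $M^\ad$. Let $F_0\subset\overline K$ be an algebraically closed field over which no $j(\tau^i)$ is rational. Then $\Gal(\overline K/KF_0)$ is large.
\end{itemize}
\end{lem}

\begin{proof}
(a) The Lie algebra of $\tM(\Q_\ell)$ is perfect for every $\ell$. For large $\ell$ the group $\tM(\Z_\ell)$ is perfect and is topologically generated by its pro-$\ell$ subgroups, whose elements are $k$-th powers.

(b) By (F5), $\Gal_K$ is large. Indeed, the hyperspecial subgroup there preserves $\Lambda_\ell$, and so equals $\tM(\Z_\ell)$ for large $\ell$. By the theory of complex multiplication, each special point of $\cA_g$ is rational over an abelian extension of a reflex field of degree at most $2^g$. Hence commutators of $(2^g)!$-th powers fix $k_0$. Now use (a).

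(c) Spread $A_\tau$ out over a smooth $F_0$-variety with function field $KF_0$. This variety maps into $j(D_\tau)$, so its generic Mumford--Tate group is $M$. By \cite{And}, its connected algebraic monodromy group is normal in $M^\der$. It omits no factor, because no $j(\tau^i)$ is constant. A finite index subgroup of the topological monodromy therefore lifts to a finitely generated Zariski dense subgroup of an arithmetic subgroup of $\tM$. By strong approximation \cite[Theorem 5.4]{Nor}, its closure in $\tM(\Af)$ is open. The Galois image is the closure of the topological monodromy.
\end{proof}

\section{Description of the types}

\subsection{Special functions}

We recall some standard facts (see \cite{Moo}). There are countably many special subdomains. They are closed under products, coordinate projections, translation by powers of $G$, and nonempty intersections. (The intersections are connected because the domains are totally geodesic.) Special points are dense in each special $D$, and $j(D)$ is a closed irreducible subvariety of dimension $\dim D$.

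Let $D\subset\HH^r$ be special, with generic Mumford--Tate group $M$. A \emph{special map} from $D$ to a power of $\HH$ is a map whose graph is special. Such a map is equivariant for a $\Q$-homomorphism from $\tM$ to a power of $\Sp_{2g}$. Two special maps which agree at a generic point are equal. A \emph{special function} on $D$ is a map $J=j\circ\psi$ with $\psi:D\to\HH$ special. Examples are the \emph{Hecke functions} $\tau\mapsto j(\delta\tau_i)$ with $\delta\in G$.

We write $\bar J$ for a finite tuple of special functions which includes the coordinates $\tau\mapsto j(\tau_i)$. The image $\bar J(D)$ is a variety finite over $j(D)$. It is defined over $k_0$, since its special points are dense.

Let $\Gamma_D$ be the group of permutations of $D$ induced by its stabiliser in $\Gamma^r$. Each special function is invariant under a congruence subgroup of $\tM(\Q)$, and so has a finite $\Gamma_D$-orbit. Hence the closure $\Pi_D$ of the image of $\Gamma_D$ in the group of permutations of the special functions is profinite.

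\begin{lem}\label{fibre}
Let $\tau$ be generic in $D$, and let $\tau'\in D$.
\begin{itemize}
\item[(a)] If $\bar J(\tau')=\bar J(\tau)$, then $\tau'=\gamma\tau$ for some $\gamma\in\Gamma_D$, and every such $\gamma$ fixes $\bar J$.
\item[(b)] Suppose that $D=D_1\times\dots\times D_k$ with each $D_i$ special, and let $J$ be a special function on $D$. There are tuples $\bar J_i$ on $D_i$, depending only on $J$, such that $J(\tau')=J(\tau)$ whenever $\tau$ and $\tau'$ have the same values under all the $\bar J_i$.
\end{itemize}
\end{lem}

\begin{proof}
(a) We have $\tau'=\gamma\tau$ with $\gamma\in\Gamma^r$. Then $\gamma D=D_{\tau'}\subset D$, so $\gamma D=D$ by dimension. For $j\circ\psi$ in $\bar J$ we have $\psi(\gamma\tau)=\gamma'\psi(\tau)$ for some $\gamma'\in\Gamma$. As $\tau$ is generic, $\psi\gamma=\gamma'\psi$.

(b) Fixing the other coordinates at special points turns $J$ into a family of special functions on $D_i$. By density, an element of $\Gamma_{D_i}$ which fixes all of these fixes $J$. Since the orbit of $J$ is finite, finitely many of them suffice. Put these into $\bar J_i$ and apply (a).
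\end{proof}

\subsection{The action of Galois}

Let $\widehat D=\varprojlim\bar J(D)$, a pro-variety over $k_0$. By Lemma \ref{fibre}(a), its fibre above $j(\tau)$ is a $\Pi_D$-torsor when $\tau$ is generic. The group $\Pi_D$ acts by permuting coordinates, so it commutes with Galois. For $K$ as in \S\ref{seclarge} we obtain a continuous homomorphism
$$\theta:\Gal(\overline K/Kk_0)\longrightarrow\Pi_D .$$

\begin{pro}\label{open}
If $\fN\subset\Gal(\overline K/Kk_0)$ is large, then $\theta(\fN)$ is open in $\Pi_D$.
\end{pro}

\begin{proof}
By strong approximation, the action of $\tM(\Q)$ on special functions extends continuously to $\tM(\Af)$. A small compact open subgroup maps onto an open subgroup $\Pi'$ of $\Pi_D$.

The values at $\tau$ of the Hecke functions are the moduli points of the lattices $s\in G\Z^{2g}$ in the spaces $H_1(A_{\tau_i},\Q)$. Both $\tM(\Af)$ and Galois act on these values by moving the lattices, the latter through $\rho$. So $\theta(\fN)\fK$ is open, where $\fK\subset\Pi_D$ is the subgroup fixing all Hecke functions.

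We claim that the closed normal subgroup $\fK'\subset\tM(\Af)$ which fixes all Hecke functions is central. Let $y\in\fK'$ lie in a compact subgroup. For each lattice $s$ as above, $ys=zs$ for some similitude $z\in\End^0(A_{\tau_i})$. Since $z$ commutes with $y$, its eigenvalues are algebraic units, and so $z\bar z=1$. By positivity of the Rosati involution, $z$ has finite order. This order divides an integer $k$ depending only on $g$. Thus $y^k$ fixes every $s$, and is central. On the other hand, suppose that an element of $\fK'$ were noncentral at $\ell$. Taking commutators with $\tM(\Q_\ell)$ would show that $\fK'\cap\tM(\Q_\ell)$ has positive dimension. It would then contain an element of infinite order lying in a compact subgroup. This proves the claim.

The group $(\theta(\fN)\cap\Pi')(\fK\cap\Pi')$ is open, and its second factor is central. Its closed commutator subgroup therefore lies in $\theta(\fN)$, and is open by Lemma \ref{large}(a).
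\end{proof}

\subsection{Bases}

Let $\cM$ be a model of $T_g$. Special points are definable, so $F$ contains a distinguished copy of $k_0$. Special maps and functions are definable too, and $\Th(j)$ says that
\begin{equation}\label{onto}
\bar J\text{ maps }D(\cM)\text{ onto the }F\text{-points of the variety }\bar J(D).
\end{equation}
For $a\in D(\cM)$ write $\hat a=(J(a))_J\in\widehat D(F)$.

Every finite tuple $a$ from $H$ lies in a smallest special subdomain $D_a$, and we call $a$ generic in $D_a$. By SF and \eqref{onto}, a tuple $a\in D(\cM)$ is generic in $D$ if and only if $j(a)$ lies on no $j(D')$ with $\dim D'<\dim D$. So genericity can be read off in the field.

Call a tuple $c$ \emph{simple} if the adjoint group of $D_c$ is $\Q$-simple. Call two simple tuples $c,c'$ \emph{related} if $D_{cc'}$ is the graph of a bijection $D_c\to D_{c'}$. A \emph{basis} of $\cM$ is a set $(c_i)_{i\in I}$ of representatives for this equivalence relation. Write $D_i=D_{c_i}$. By Goursat's lemma, any finitely many members of a basis form a generic point of the product of their $D_i$.

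Every $a\in H$ is the image of such a point under a special bijection. To see this, decompose $D_a$ according to the $\Q$-simple factors of its adjoint group, and take the slices through a fixed special point. The projections onto these slices are special maps, and together they identify $D_a$ with the product of the slices. They send $a$ to simple tuples, no two of which are related. If $a$ is special, the product is empty.

\begin{lem}\label{basis}
Let $(c_i)$ be a basis of $\cM$, let $\cM'$ be another model of $T_g$, and let $\sigma:F\to F'$ be an isomorphism over $k_0$. Suppose that $c_i'\in D_i(\cM')$ and $\sigma\hat c_i=\hat c_i'$ for all $i$. Then $\sigma$ extends to an isomorphism $\cM\to\cM'$ sending $c_i$ to $c_i'$.
\end{lem}

\begin{proof}
Let $c$ be a finite tuple of distinct members of the basis, and $c'$ the corresponding tuple in $\cM'$. Since $j(c')=\sigma j(c)$, both are generic in the same product $D$. Put $\varphi(\psi(c))=\psi(c')$ for every special map $\psi$ on $D$. For special $D'$, the conditions $\psi(c)\in D'$ and $\psi(c')\in D'$ are both equivalent to $\psi(D)\subset D'$. Equality and the graphs of the elements of $G$ are special. So $\varphi$ is a well defined embedding of $H$ in $H'$.

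Let $J=j\circ\psi$, and take $\bar J_i$ as in Lemma \ref{fibre}(b). The tuples $\sigma((\bar J_i(c_i))_i,J(c))$ and $((\bar J_i(c'_i))_i,J(c'))$ lie on the variety $((\bar J_i)_i,J)(D)$, and they agree except possibly in the last entry. Embed their coordinates in $\C$ over $k_0$. Lemma \ref{fibre}(b) shows that the last entries agree too. Hence $j\varphi=\sigma j$. The image of $\varphi$ is $\Gamma$-stable and meets every fibre of $j$, so $\varphi$ is onto by SF.
\end{proof}

\section{Sufficient conditions}

For a subset $X\subset F$, let $F_X$ be the algebraic closure of $\Q(X)$ in $F$. Let $\cM_X$ be the substructure on $F_X$ and $j^{-1}(\cA_g(F_X))$.

\begin{pro}\label{extend}
Let $\cM$ and $\cM'$ be models of $T_g$, and let $\beta:B\to B'$ be a bijection between transcendence bases of their fields.
\begin{itemize}
\item[(i)] Let $X_0\subset B$ be finite. Every isomorphism $\cM_{X_0}\to\cM'_{\beta X_0}$ which agrees with $\beta$ on $X_0$ extends to an isomorphism $\cM\to\cM'$ which agrees with $\beta$.
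\item[(ii)] Suppose that the Mumford--Tate conjecture holds for products of $g$-dimensional abelian varieties over number fields. Then $\cM\cong\cM'$.
\end{itemize}
\end{pro}

\begin{proof}
Identify $F'$ with $F$ by an isomorphism over $k_0$ which extends $\beta$ and, in case (i), the given map. Let $\fG$ be the profinite group $\Aut(F/F_{X_0}(B))$ in case (i), and $\Aut(F/k_0(B))$ in case (ii). Take a basis $(c_i)$ of $\cM$. We shall find $\sigma\in\fG$ and $c'_i$ as in Lemma \ref{basis}.

The \emph{support} of $i$ is the least finite $X\subset B$ such that $j(c_i)$, and hence $\hat c_i$, is rational over $F_X$. Only countably many indices have a given support. In case (i), the given isomorphism provides $c_i'$ whenever the support is contained in $X_0$. We discard these indices, since $\fG$ fixes their $\hat c_i$. Well-order the remaining indices first by the size of the support, then by a well-ordering of the supports, and in order type at most $\omega$ within each support. Let $\fG_i\subset\fG$ be the subgroup which fixes $\hat c_k$ for all $k<i$.

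We claim that $\fG_i\hat c_i$ is open in the fibre of $\widehat D_i$ above $j(c_i)$. Let $X$ be the support of $i$. Let $c$ consist of $c_i$ and the finitely many earlier $c_k$ with support $X$, so that $D=D_c$ is the product of their domains. Embed $F_X$ in $\C$ over $k_0$. Then $j(c)=j(\tau)$ for some $\tau$ generic in $D$. Let $K$ be a finite extension of $\Q(X)$ over which $A_\tau$ is defined, as in \S\ref{seclarge}.

If $X=\emptyset$, then we are in case (ii), and $\fN=\Gal(\Qb/Kk_0)$ is large by Lemma \ref{large}(b). Otherwise, for $x\in X$ put $\fG^x=\Aut(F/KF_{B\setminus\{x\}})$. The fields $F_X$ and $F_{B\setminus\{x\}}$ are linearly disjoint over $F_{X\setminus\{x\}}$. So $\fG^x$ restricts onto $\Gal(F_X/KF_{X\setminus\{x\}})$, which is large by Lemma \ref{large}(c). The groups $\fG^x$ are normal in $\Aut(F/K(B))$, so their intersection contains their iterated commutator. By Lemma \ref{large}(a), the restriction $\fN$ of $\bigcap_x\fG^x$ to $F_X$ is large. Every earlier support other than $X$ omits some $x\in X$, and so does $X_0$ in case (i).

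In all cases, then, each element of $\fN$ extends to an element of $\fG$ which fixes the earlier $\hat c_k$ with support other than $X$. By Proposition \ref{open}, $\theta(\fN)$ is open in $\Pi_D$, and $\Pi_D$ surjects onto the product of the $\Pi_{D_k}$ for $c_k$ in $c$. So the elements of $\fN$ which act trivially on the earlier factors have open image in $\Pi_{D_i}$. This proves the claim.

We now choose the $c_i'$ by transfinite recursion, keeping the closed sets
$$\Sigma_i=\{\sigma\in\fG:\ \sigma\hat c_k=\hat c_k'\text{ for all }k<i\}$$
nonempty. Let $\sigma\in\Sigma_i$. By the claim, there is a tuple $\bar J$ such that every point of $\widehat D_i$ which agrees with $\hat c_i$ on $\bar J$ lies in $\fG_i\hat c_i$. By \eqref{onto}, there is $c_i'\in D_i(\cM')$ with $\bar J(c_i')=\sigma\bar J(c_i)$. Then $\sigma^{-1}\hat c_i'=\sigma_1\hat c_i$ for some $\sigma_1\in\fG_i$, and $\sigma\sigma_1\in\Sigma_{i+1}$. At limit stages, and at the end, the intersection is nonempty by compactness.

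Lemma \ref{basis} gives the isomorphism. In case (i) it extends the given one, because each element of $H$ in $\cM_{X_0}$ is a special image of basis members with support contained in $X_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmcat}]
The statement for arbitrary $g$ is Proposition \ref{extend}(i) with $X_0=\emptyset$. For $g\le8$, Theorem \ref{thmmt} and Proposition \ref{extend}(ii) show that the transcendence degree determines the model. By SF we have $|H|=|F|$, so only existence remains.

A suitable countable elementary substructure of the standard model satisfies SF and has infinite transcendence degree. Now let $\cM$ be any model with an infinite transcendence basis $B$, and let $x\in B$. By Proposition \ref{extend}(i), any element of $\cM$ can be moved into $\cM_{B\setminus\{x\}}$ by an automorphism which fixes a given finite subset of $\cM_{B\setminus\{x\}}$. By the Tarski--Vaught test, $\cM_{B\setminus\{x\}}$ is an elementary substructure. It is isomorphic to $\cM$, so $\cM$ has a proper elementary extension of the same cardinality which satisfies SF. Unions of elementary chains preserve SF, and give models of every infinite cardinality.
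\end{proof}

\section{A final remark}

One would like $T_g$ to be categorical for every $g$. By Proposition \ref{extend}, the only missing ingredient is the Mumford--Tate conjecture over number fields, and the necessary conditions found in \cite{Har,DH,Ete} indicate that it cannot be avoided. The first case beyond our method is a ninefold with an action of an imaginary quadratic field, for which $\fh_U\subset\fm_U$ might be $\fsl_3\otimes\fsl_3\subset\fsl_9$. In the proof of Lemma \ref{aux} we used that there are about $L/\log L$ primes of size $L$, each aligned with probability about $1/L$. In the building of $\PGL_3$ the corresponding probability is about $1/L^2$, and the induction no longer closes.

\end{document}
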